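\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{tikz-cd}
\usepackage[colorlinks]{hyperref}

\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Ee}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Hol}{\mathcal{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Rem}[Thm]{Remark}

\begin{document}

\title[Exactness and amenability for foliations]{Full ellipticity, exactness and amenability for foliation groupoids}
\author{Claude}
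\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every closed saturated subset of a Hausdorff foliation groupoid gives a short exact sequence of reduced $C^*$-algebras. Full ellipticity can therefore be tested leaf by leaf, with no amenability assumption and no uniform bound on the inverses. We also prove that such a groupoid is amenable as soon as its maximal and reduced $C^*$-algebras agree, and that it is amenable at infinity as soon as it is amenable almost everywhere. For Lie manifolds whose boundary carries a codimension one foliation with Hausdorff holonomy groupoid, amenability turns out to be necessary for the usual Fredholm criterion. These results come from one construction, that of random transverse paths whose law is almost invariant under holonomy.
\end{abstract}

\begin{quote}
\footnotesize{{\sc R\'esum\'e.} Tout ferm\'e satur\'e d'un groupo\"ide de feuilletage s\'epar\'e d\'efinit une suite exacte de $C^*$-alg\`ebres r\'eduites. L'ellipticit\'e pleine se teste donc feuille par feuille. Un tel groupo\"ide est moyennable d\`es que ses $C^*$-alg\`ebres maximale et r\'eduite co\"incident, et moyennable \`a l'infini d\`es qu'il est moyennable presque partout. Les preuves reposent sur des chemins al\'eatoires dont la loi est presque invariante par l'holonomie.}
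\end{quote}

\section{Introduction}

Since the longitudinal index theorem of Connes and Skandalis \cite{CS}, much of index theory on foliated and singular spaces has been phrased in terms of a Lie groupoid $\G\rightrightarrows M$. A pseudodifferential operator is then an equivariant family $P=(P_y)_{y\in M}$, and a closed saturated subset $F\subset M$ plays the role of a boundary at infinity. One would like an elliptic operator to be invertible modulo the algebra of $O=M\setminus F$ as soon as $P_y$ is invertible for all $y\in F$. This principle rests on the exactness of
\begin{equation}\label{eq:seq}
0\longrightarrow C^*_r(\G_O)\longrightarrow C^*_r(\G)\longrightarrow C^*_r(\G_F)\longrightarrow 0 .
\end{equation}
The corresponding sequence of maximal algebras is always exact, but invertibility in a maximal algebra cannot be read from the operators $P_y$. The reduced sequence can fail to be exact, as Skandalis discovered \cite[Appendix]{Ren}, and Higson, Lafforgue and Skandalis turned this failure into counterexamples to the Baum--Connes conjecture \cite{HLS}. It has become customary either to use maximal algebras, as in \cite{CRW}, or to assume amenability, as in \cite{LMN,CNQ}. Amenability is the standing hypothesis in the work of Bohlen and Lescure on $F$-full ellipticity and geometric $K$-homology \cite{BL}, which is our starting point.

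We determine the role of this hypothesis for \emph{Hausdorff foliation groupoids}, that is, Hausdorff Lie groupoids with discrete isotropy groups. This class contains:
\begin{itemize}
\item The holonomy and monodromy groupoids of a foliation, whenever they are Hausdorff. The holonomy groupoid is Hausdorff for all real analytic foliations and for all foliations without holonomy.
\item The transformation groupoid of any countable group acting by diffeomorphisms on a manifold.
\end{itemize}
There are two questions. Is \eqref{eq:seq} exact without amenability? Can the two completions agree without amenability? We answer both, and obtain a third result along the way. For every Hausdorff foliation groupoid:
\begin{enumerate}
\item The sequence \eqref{eq:seq} is exact for every $F$ (Theorem \ref{Thm:exact}). If $M$ is compact, an elliptic operator $P$ is invertible modulo $C^*_r(\G_O)$ if and only if each $P_y$, $y\in F$, is invertible (Theorem \ref{Thm:full}).
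\item $C^*(\G)=C^*_r(\G)$ if and only if $\G$ is amenable (Theorem \ref{Thm:WC}).
\item If the von Neumann algebra of $\G$ for the Lebesgue measure class is injective, then $C^*_r(\G)$ is exact and the Baum--Connes assembly map is split injective. In codimension one, $\G$ is then amenable and the assembly map is bijective (Corollary \ref{Cor:BC}).
\end{enumerate}
By (1), the failure of exactness used in \cite{HLS} cannot occur for a foliation with Hausdorff holonomy groupoid, nor for the action of a countable group on a manifold by diffeomorphisms.

The property in (1) is called \emph{inner exactness} in \cite{AD}, and (2) is known as the \emph{weak containment problem}. To our knowledge, the earlier general results on both assume some form of exactness from the outset. For actions of exact groups, (1) is immediate from the definition in \cite{KW}, and (2) is due to Matsumura \cite{Mat} and Buss--Echterhoff--Willett \cite{BEW}. Kranz proved (2) for \'etale groupoids which are strongly amenable at infinity \cite{Kr}. Pointwise invertibility criteria were obtained for amenable groupoids by Exel \cite{Ex} and Nistor--Prudhon \cite{NP}. Here differentiability replaces all such assumptions. Statement (1) is false for non-Hausdorff holonomy groupoids \cite{Ren,HLS}, and both (1) and (2) are false for Hausdorff \'etale groupoids over totally disconnected spaces \cite{HLS,Wi}.

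Statement (1) does not extend to all Lie manifolds. For the manifolds with foliated boundary considered in \cite{Ro,BL}, our method gives instead a converse: in codimension one, amenability of the boundary foliation is necessary for the Fredholm criterion (Theorem \ref{Thm:boundary}). We do not address the injectivity of the comparison map of \cite{BL}.

The proofs rest on the following construction. A point close to a closed set can be joined to that set by a short random path, in such a way that a change of coordinates hardly changes the law of the path in total variation. A vector supported on a part of a leaf close to $F$ can then be carried into the leaves of $F$, however large that part may be. Several ingredients are borrowed. The idea of absorbing the second derivative of a diffeomorphism into a Brownian motion comes from the quasi-invariant measures of Shavgulidze \cite{Sh}. The first derivative is handled by passing to transverse frames, in the spirit of Connes \cite{Co}, and by the classical amenability of the action of $\GL_q(\Rr)$ on flags. The use of Arveson's extension theorem in Section \ref{Sec:WC} follows \cite{Mat,BEW,Kr}.

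\subsection*{Overview}
\begin{itemize}
\item In Section \ref{Sec:gpd} we reduce to \'etale groupoids and recall how arrows are continued along paths. The uniqueness of this continuation is where the Hausdorff property enters.
\item In Section \ref{Sec:paths} we construct the random paths. The main result is Theorem \ref{Thm:paths}, which involves no operator algebras.
\item In Section \ref{Sec:exact} we take $F$ as the target of the paths and prove that \eqref{eq:seq} is exact. We deduce the criterion for full ellipticity.
\item In Section \ref{Sec:WC} we take a random point as the target. This proves the amenability of the action on the bundle $X$ of transverse flags, from which (2), (3) and the result on foliated boundaries follow.
\end{itemize}
For an \'etale groupoid $G$, the results on amenability fit into the following diagram. In codimension one all five conditions are equivalent.
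\[
\begin{tikzcd}[column sep=small]
G\text{ amenable}\arrow[r,Leftrightarrow]\arrow[d,Rightarrow] & C^*(G)=C^*_r(G)\arrow[d,Rightarrow] & \\
\mathrm{Leb}\text{ amenable}\arrow[r,Leftrightarrow] & \mathrm{Leb}\text{ tempered}\arrow[r,Rightarrow] & G\ltimes X\text{ amenable}
\end{tikzcd}
\]

\section{Foliation groupoids}\label{Sec:gpd}

\subsection*{Completions, transversals and flags}
Manifolds are second countable. Except in the last subsection of Section \ref{Sec:WC}, they have no boundary and all groupoids are Hausdorff. Amenability of a groupoid means topological amenability \cite{AR}.

Let $\G\rightrightarrows M$ be a Lie groupoid. We write $\G_y=s^{-1}(y)$ and $\G^y=r^{-1}(y)$, and denote by $\pi_y$ the regular representation on $L^2(\G_y)$. If $F$ is closed and saturated, the restriction of $a\in C^*_r(\G)$ to $C^*_r(\G_F)$ has norm
\[
\|a\|_F=\sup_{y\in F}\|\pi_y(a)\| .
\]
The sequence \eqref{eq:seq} is exact if and only if
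\begin{equation}\label{eq:dist}
\dist\big(a,C^*_r(\G_O)\big)=\|a\|_F\qquad\text{for all }a\in C^*_r(\G).
\end{equation}
The inequality $\ge$ always holds, and it suffices to check the other one for $a\in C_c(\G)$. We call $\G$ \emph{inner exact} if \eqref{eq:dist} holds for every $F$.

A foliation groupoid is equivalent to an \'etale Lie groupoid, obtained by restriction to a complete transversal \cite{CM}. An equivalence induces compatible Morita equivalences of the maximal and of the reduced algebras \cite{SW}, under which the ideals attached to open saturated sets correspond. It also preserves amenability \cite{AR}. Taking a countable disjoint union of discs as transversal, we may therefore work with an \'etale Lie groupoid
\[
G\rightrightarrows Y,\qquad Y\text{ open in }\Rr^q .
\]
The integer $q$ is the codimension. The case $q=0$ reduces to discrete groups, where our results are classical, so we assume $q\ge1$. The operator $\pi_y(a)$ has the matrix $\big(a(\gamma'\gamma^{-1})\big)_{\gamma',\gamma\in G_y}$.

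An open bisection $U\subset G$ defines a diffeomorphism $h_U:s(U)\to r(U)$. For $\sigma\in U$ we let $D\sigma$ be the derivative of $h_U$ at $s(\sigma)$. A \emph{frame} is a pair $f=(y,A)\in\Rr^q\times\GL_q(\Rr)$. A local diffeomorphism $h$ acts on frames by $hf=(h(y),Dh(y)A)$, and so $G$ acts on the frames over $Y$. Let $B$ be the group of upper triangular matrices with positive diagonal. The \emph{flag bundle} is the $G$-space
\[
p:X=Y\times\GL_q(\Rr)/B\longrightarrow Y .
\]
Its fibres are compact, since $\GL_q(\Rr)/B\simeq \mathrm{O}(q)$.

Let $C\subset G$ be compact and set $K=s(C)\cup r(C)$. By compactness there is $\rho>0$ with the following properties. The balls of radius $\rho$ centred in $K$ lie in $Y$. Each $\sigma\in C$ lies in a bisection whose source is the open ball of radius $\rho$ about $s(\sigma)$. The corresponding diffeomorphisms $h_\sigma$ and their inverses have first and second derivatives bounded independently of $\sigma$. We keep the notation $K$, $\rho$, $h_\sigma$ whenever $C$ is given.

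\begin{Def}
Let $Z,Z'$ be closed subsets of $Y$. We say that $\sigma\in C$ \emph{carries $Z$ to $Z'$} if, for all $y$ in the domain of $h_\sigma$, we have $y\in Z\Leftrightarrow h_\sigma(y)\in Z'$.
\end{Def}

We need two cases: $Z=Z'$ saturated, and $Z=\{z\}$, $Z'=\{h_\sigma(z)\}$.

\subsection*{Continuation along paths}
Let $\Omega$ be the Polish space of continuous paths $\omega:[0,1]\to Y$. A \emph{lift} of $\omega$ is a continuous path $\tilde\omega$ in $G$ with $s\circ\tilde\omega=\omega$. The set of times at which two lifts agree is open because $G$ is \'etale, and closed because $G$ is Hausdorff. Hence a lift is determined by its value at any one time.

For $\sigma\in G$, let $\Omega_\sigma$ be the set of paths having a lift $\tilde\omega$ with $\tilde\omega(0)=\sigma$. For such a path we put
\[
\sigma\omega=r\circ\tilde\omega\in\Omega,\qquad \sigma^\omega=\tilde\omega(1)\in G .
\]
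Covering a lift by finitely many bisections, one sees that the condition $\omega\in\Omega_\sigma$ is open among the pairs with $\omega(0)=s(\sigma)$, and that $\sigma\omega$ and $\sigma^\omega$ are continuous in $(\sigma,\omega)$. If $\sigma\in C$ and $\omega$ is a path from $s(\sigma)$ of diameter less than $\rho$, then $\omega\in\Omega_\sigma$ and $\sigma\omega=h_\sigma\circ\omega$.

\begin{Lem}\label{Lem:cont}
\begin{enumerate}
\item The map $\omega\mapsto\sigma\omega$ is a homeomorphism $\Omega_\sigma\to\Omega_{\sigma^{-1}}$.
\item Let $\omega\in\Omega_\sigma$ and $s(\tau)=r(\sigma)$. Then $\sigma\omega\in\Omega_\tau$ if and only if $\omega\in\Omega_{\tau\sigma}$. In that case $(\tau\sigma)\omega=\tau(\sigma\omega)$ and $(\tau\sigma)^\omega=\tau^{\sigma\omega}\sigma^\omega$.
\item For fixed $\omega$, the map $\sigma\mapsto\sigma^\omega$ is injective on its domain.
\end{enumerate}
\end{Lem}
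\begin{proof}
For (1) and (2), take pointwise inverses and products of lifts. Assertion (3) says that a lift is determined by its value at time $1$.
\end{proof}

If $\Pp$ is a measure on paths starting at $s(\sigma)$, we denote by $\sigma_*\Pp$ the image of $\Pp|_{\Omega_\sigma}$ under $\omega\mapsto\sigma\omega$. The norm of a signed measure is its total variation.

\section{From frames to random paths}\label{Sec:paths}

\subsection*{Steps}
Given a frame $f=(y,A)$, a non-empty set $Z\subset\Rr^q$ and $0<\delta<1$, we put
\[
Z_f=A^{-1}(Z-y),\qquad
w_{f,Z}(e)=\big(\tfrac{\delta}{4}-\dist(e,Z_f)\big)_+\,\big(3\delta-|e|\big)_+\quad(e\in\Rr^q).
\]
Thus $Z_f$ is the set $Z$ as seen from the frame $f$.

\begin{Def}
A \emph{step of size $\delta$ from $f$ towards $Z$} is the random curve of frames
\[
f(t)=\big(y(t),\,A\Phi(t)\big),\qquad y(t)=y+\int_0^tA\Phi(t')e\,dt',\qquad 0\le t\le1 .
\]
Here $e$ is a random vector with density proportional to $w_{f,Z}$, with the convention $e=0$ if $w_{f,Z}$ vanishes identically. The process $\Phi$, with values in $\GL_q(\Rr)$, solves the linear It\^o equation
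\begin{equation}\label{eq:sde}
d\Phi=\sqrt\delta\;\Phi\,dW,\qquad\Phi(0)=1,
\end{equation}
where $W$ is a standard Brownian motion in $M_q(\Rr)$ independent of $e$. The step is \emph{good} if $\|\Phi(t)-1\|<\delta^{1/4}$ for all $t$.
\end{Def}

We refer to \cite{KS} for linear stochastic equations and Girsanov's theorem. The point of the definition is that a change of coordinates perturbs \eqref{eq:sde} by a drift of order $\delta$, which is small compared with the noise $\sqrt\delta$.

\begin{Lem}\label{Lem:step}
Let $C\subset G$ be compact and $L\ge1$. There are $c,\delta_0>0$ with the following property. Let $\delta\le\delta_0$, let $Z\subset Y$ be closed, and let $f=(y,A)$ satisfy $\|A^{\pm1}\|\le L$ and $\dist(0,Z_f)\le\delta$.
\begin{enumerate}
\item A step of size $\delta$ from $f$ towards $Z$ is good with probability at least $1-c\sqrt\delta$. A good step satisfies $|y(t)-y|\le6L\delta$ and $\dist(0,Z_{f(1)})\le\delta/2$.
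\item Suppose that $\sigma\in C$ carries $Z$ to $Z'$ and that $|y-s(\sigma)|\le\rho/2$. Then this step can be coupled with a step of size $\delta$ from $h_\sigma f$ towards $Z'$ so that, with probability at least $1-c\sqrt\delta$, the first is good and the second is its image under $h_\sigma$.
\end{enumerate}
\end{Lem}
\begin{proof}
The letter $c$ denotes constants depending only on $C$, $L$ and $q$, and $\delta$ is small.

(1) The It\^o isometry and the inequalities of Doob and Gronwall give $\Ee\sup_t\|\Phi(t)-1\|^2\le c\delta$. Chebyshev's inequality gives the first assertion. Almost surely $|e|<3\delta$ and $\dist(e,Z_f)<\delta/4$. For a good step we obtain the bound on $|y(t)-y|$, and $\bar e=\int_0^1\Phi(t)e\,dt$ satisfies $|\bar e-e|\le3\delta^{5/4}$. Since $Z_{f(1)}=\Phi(1)^{-1}(Z_f-\bar e)$,
\[
\dist(0,Z_{f(1)})\le(1-\delta^{1/4})^{-1}\big(\delta/4+3\delta^{5/4}\big)\le\delta/2 .
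\]

(2) Write $h=h_\sigma$ and $f'=hf=(h(y),A')$. We compare first the laws of $e$, then the noises.

The map
\begin{equation}\label{eq:T}
T(e)=A'^{-1}\big(h(y+Ae)-h(y)\big)
\end{equation}
and its inverse are defined on a ball of fixed radius about $0$, where they satisfy $|T^{\pm1}(e)-e|\le c|e|^2$. On this ball $T$ maps points of $Z_f$ to $Z'_{f'}$, and $T^{-1}$ maps points of $Z'_{f'}$ to $Z_f$. Let $|e|\le3\delta$. Then $\dist(e,Z_f)\le4\delta$. Applying $T$ to a nearest point of $Z_f$, and then $T^{-1}$ to a nearest point of $Z'_{f'}$, we get
\[
\big|\dist(e,Z'_{f'})-\dist(e,Z_f)\big|\le c\delta^2 .
\]
Therefore $\int|w_{f',Z'}-w_{f,Z}|\le c\delta^{q+3}$. On the other hand $w_{f,Z}\ge\delta^2/8$ on the ball of radius $\delta/8$ about a point of $Z_f$ nearest to $0$, so $\int w_{f,Z}\ge\delta^{q+2}/c$. The two laws of $e$ thus differ by at most $c\delta$ in norm.

Now fix $e$. Let $t_0\le1$ be the first time at which $\|\Phi-1\|=\delta^{1/4}$, with $t_0=1$ if there is none. For $t\le t_0$ the point $y(t)$ lies in the domain of $h$. The matrix $J(t)=Dh(y(t))$ is of class $C^1$ in $t$, and $\|\dot J\|\le c|\dot y|\le c\delta$. Set $\Phi'=A'^{-1}JA\Phi$. Then $\Phi'(0)=1$ and
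\[
hf(t)=\Big(h(y)+\int_0^tA'\Phi'(t')e\,dt',\ A'\Phi'(t)\Big).
\]
Since $J$ has finite variation,
\[
d\Phi'=\Phi'\big(\theta\,dt+\sqrt\delta\,dW\big),\qquad
\theta=(JA\Phi)^{-1}\dot JA\Phi,\qquad\|\theta\|\le c\delta .
\]
Put $v=\theta/\sqrt\delta$ up to time $t_0$ and $v=0$ afterwards, and let $W'(t)=W(t)+\int_0^tv$. By pathwise uniqueness, the curve of frames built from $(f',e,W')$ equals $hf(t)$ up to time $t_0$. It does so on all of $[0,1]$ when the first step is good.

The drift $v$ is adapted and bounded by $c\sqrt\delta$. By Girsanov's theorem, $W'$ is a Brownian motion for the equivalent probability with density
\[
D=\exp\Big(-\int_0^1\langle v,dW\rangle-\frac12\int_0^1|v|^2dt\Big).
\]
We have $\Ee D=1$ and $\Ee D^2\le \exp(c\delta)$, hence $\Ee|D-1|\le c\sqrt\delta$. So the law of $W'$ given $e$ is within $c\sqrt\delta$ of the Wiener measure.

It follows that the law of the curve built from $(f',e,W')$ is within $c\sqrt\delta$ of the law of a step from $f'$ towards $Z'$. A maximal coupling of these two laws, together with (1), completes the proof.
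\end{proof}

\subsection*{Paths ending in a closed set}
If $h$ is a diffeomorphism and $k$ a function, we write $h_\#k=(k/|\det Dh|)\circ h^{-1}$ for the density of the image of the measure $k(z)\,dz$.

\begin{Thm}\label{Thm:paths}
Let $C\subset G$ be compact and $0<\eps<\rho$. There are $0<\eta<\eps$ and probability measures $\Pp_{x,Z}$ on $\Omega$, defined for $x\in p^{-1}(K)$ and closed $Z\subset Y$ with $\dist(p(x),Z)\le\eta$, and Borel in $x$, such that:
\begin{enumerate}
\item $\Pp_{x,Z}$ is carried by the paths from $p(x)$ to $Z$ of diameter less than $\eps$.
\item If $\sigma\in C$ has source $p(x)$ and carries $Z$ to $Z'$, then
\[
\|\sigma_*\Pp_{x,Z}-\Pp_{\sigma x,Z'}\|\le\eps
\]
whenever both measures are defined.
\end{enumerate}
Moreover there are probability densities $k_x$ on $Y$, for $x\in p^{-1}(K)$, such that:
\begin{enumerate}
\item[(3)] $k_x(z)$ is continuous in $(x,z)$ and vanishes for $|z-p(x)|\ge\eta$, and $\|(h_\sigma)_\#k_x-k_{\sigma x}\|_{L^1}\le\eps$ for all $\sigma\in C$ with source $p(x)$.
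\end{enumerate}
\end{Thm}
\begin{proof}
\emph{Choice of a frame.} For $\sigma\in C$ and $R\in \mathrm{O}(q)$ write $D\sigma\,R=R'b_0$, with $R'\in \mathrm{O}(q)$ and $b_0\in B$. The elements $b_0$ stay in a compact set. The group $B$ is solvable, hence amenable. So there is a probability density $\beta\in C_c(B)$, for a left Haar measure, such that $\|\beta(b_0^{-1}\,\cdot)-\beta\|_{L^1}\le\eps/2$ for all these $b_0$. For $x=(y,RB)$, let $\lambda_x$ be the law of the frame $(y,Rb)$ when $b$ has density $\beta$. Then
\begin{equation}\label{eq:folner}
\|\sigma_*\lambda_x-\lambda_{\sigma x}\|\le\eps/2\qquad(\sigma\in C,\ p(x)=s(\sigma)).
\end{equation}
Choose $L$ such that the frames in the supports of the $\lambda_x$, and their images under elements of $C$, satisfy $\|A^{\pm1}\|\le L/2$.

\emph{Paths from a frame.} Let $\delta>0$ be small, and put $\delta_n=2^{-n}\delta$ and $\eta=\delta/L$. Let $f=(y,A)$ satisfy $y\in K$, $\|A^{\pm1}\|\le L/2$ and $\dist(y,Z)\le\eta$. Then $\dist(0,Z_f)\le\delta$. Starting from $f_0=f$, perform successive steps towards $Z$ of sizes $\delta_0,\delta_1,\dots$, each starting at the endpoint $f_n=(y_n,A_n)$ of the previous one.

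Take $\delta$ so small that Lemma \ref{Lem:step} applies, $\prod_n(1-\delta_n^{1/4})^{-1}\le2$ and $24L\delta<\eps$. By induction, as long as all the steps are good we have
\[
\|A_n^{\pm1}\|\le L,\qquad \dist(0,Z_{f_n})\le\delta_n,\qquad |y_n-y|\le12L\delta<\rho/2 .
\]
Hence all the steps are good with probability at least $1-c\sum_n\sqrt{\delta_n}$. On this event, run the $n$-th step during the time interval $[1-2^{-n},1-2^{-n-1}]$. The base points form a path which extends continuously to time $1$. It has diameter less than $\eps$, so it lies in $Y$, and it ends in $Z$ because $\dist(y_n,Z)\le L\delta_n$. Let $\Pp_{f,Z}$ be its law, conditional on all the steps being good. This measure is Borel in $f$.

Suppose that $f\in\supp\lambda_x$ and that $\sigma,Z,Z'$ are as in (2). Couple the steps from $f$ and from $\sigma f$ one after the other by Lemma \ref{Lem:step}(2), as long as no failure has occurred. The total probability of a failure is $O(\sqrt\delta)$, and so is the effect of the two conditionings. For $\delta$ small enough we get
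\begin{equation}\label{eq:frames}
\|\sigma_*\Pp_{f,Z}-\Pp_{\sigma f,Z'}\|\le\eps/2 .
\end{equation}
The measures $\Pp_{x,Z}=\int\Pp_{f,Z}\,d\lambda_x(f)$ satisfy (1), and (2) follows from \eqref{eq:folner} and \eqref{eq:frames}.

\emph{The densities.} Let $e$ be a random vector with a fixed smooth density supported in the unit ball. For $t>0$ let $k_f$ be the density of $y+tAe$. If $\sigma f=(y',A')$, then $(h_\sigma)_\#k_f$ is the density of $y'+A'T(te)$, with $T$ as in \eqref{eq:T}. As $t\to0$, the map $e\mapsto T(te)/t$ tends to the identity in $C^1$ on the unit ball, uniformly in $\sigma$ and $f$. For $t$ small we thus have $\|(h_\sigma)_\#k_f-k_{\sigma f}\|_{L^1}\le\eps/2$ and $tL<\eta$. By \eqref{eq:folner}, the densities $k_x=\int k_f\,d\lambda_x(f)$ satisfy (3).
\end{proof}

\begin{Rem}
No regularity of $Z$ is required, and only two derivatives of the holonomy maps have been used.
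\end{Rem}

\section{Exactness and full ellipticity}\label{Sec:exact}

\subsection*{The exact sequence}

\begin{Thm}\label{Thm:exact}
Every Hausdorff foliation groupoid is inner exact.
\end{Thm}
\begin{proof}
We prove \eqref{eq:dist} for $G\rightrightarrows Y$, a non-empty closed saturated set $F\subset Y$ and $a\in C_c(G)$. Let $C$ be a compact neighbourhood of $\supp a$. Let $N$ bound the number of elements of $C$ with a given source or a given range.

For small $\eps$, consider a lift of a path of diameter less than $\eps$. If it meets $\supp a$, then by uniqueness it stays in a small bisection contained in $C$. So there is a function $\varpi$, with $\varpi(\eps)\to0$ as $\eps\to0$, such that
\begin{equation}\label{eq:modulus}
|a(\sigma^\omega)-a(\sigma)|\le\varpi(\eps)\,1_C(\sigma)
\end{equation}
for all $\sigma\in G$ and all $\omega\in\Omega_\sigma$ of diameter less than $\eps$.

Fix a small $\eps$ and apply Theorem \ref{Thm:paths}. Choose $\chi\in C_c(O)$ with $0\le\chi\le1$ and $\chi=1$ on $\{y\in K:\dist(y,F)\ge\eta\}$. The element $a'=(1-\chi)a(1-\chi)$ differs from $a$ by an element of $C_c(G_O)$. It suffices to show that
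\begin{equation}\label{eq:goal}
\|\pi_y(a')\|\le\|a\|_F+N\big(\varpi(\eps)+\eps\|a\|_\infty\big)\qquad\text{for all }y\in Y .
\end{equation}
For this, it is enough to prove the same bound for the norm of the matrix $\big(a(\gamma'\gamma^{-1})\big)_{\gamma',\gamma\in S}$, where $S\subset G_y$ is any finite set such that $r(\gamma)\in K$ and $\dist(r(\gamma),F)\le\eta$ for all $\gamma\in S$. Fix such an $S$ and a flag $x$ over $y$, and put $\Pp_\gamma=\Pp_{\gamma x,F}$ for $\gamma\in S$.

\medskip\emph{A measured equivalence relation.} Consider the Borel space
\[
\Sigma=\{(\gamma,\omega)\in S\times\Omega:\ \omega(0)=r(\gamma),\ \omega(1)\in F\}.
\]
Declare $(\gamma,\omega)\sim(\sigma\gamma,\sigma\omega)$ whenever $\sigma\gamma\in S$ and $\omega\in\Omega_\sigma$. The second pair belongs to $\Sigma$ because $F$ is saturated. By Lemma \ref{Lem:cont} this is an equivalence relation, and each class contains at most one pair above each element of $S$.

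Let $m$ be the measure on $\Sigma$ whose part above $\gamma$ is
\[
m_\gamma=\sum_{\gamma_1\in S}(\gamma\gamma_1^{-1})_*\Pp_{\gamma_1}.
\]
Lemma \ref{Lem:cont}(2), applied to each term, gives $\sigma_*m_\gamma=m_{\sigma\gamma}|_{\Omega_{\sigma^{-1}}}$ when $\gamma,\sigma\gamma\in S$. In other words $m$ is invariant under $\sim$. Order $S$, and let $\Sigma_0$ be the Borel set of pairs which come first in their class. Invariance gives
\begin{equation}\label{eq:disint}
L^2(\Sigma,m)=\int_{\Sigma_0}^\oplus\ell^2\big([\gamma_0,\omega_0]\big)\,dm(\gamma_0,\omega_0),
\end{equation}
where the brackets denote equivalence classes.

\medskip\emph{An operator which only sees $F$.} Let $\tilde a$ be the operator on \eqref{eq:disint} which acts in each class, with matrix entry $a(\sigma^\omega)$ from $(\gamma,\omega)$ to $(\sigma\gamma,\sigma\omega)$. By Lemma \ref{Lem:cont}(3), the map
\[
[\gamma_0,\omega_0]\longrightarrow G_{\omega_0(1)},\qquad(\tau\gamma_0,\tau\omega_0)\longmapsto\tau^{\omega_0},
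\]
is injective. By Lemma \ref{Lem:cont}(2), it identifies the matrix of $\tilde a$ on this class with a compression of $\pi_{\omega_0(1)}(a)$. Since $\omega_0(1)\in F$, we conclude that $\|\tilde a\|\le\|a\|_F$.

\medskip\emph{Comparison of the two operators.} We have $\Pp_\gamma\le m_\gamma$. Let $g_\gamma=d\Pp_\gamma/dm_\gamma$, and define an isometry
\[
V:\ell^2(S)\to L^2(\Sigma,m),\qquad(V\xi)(\gamma,\omega)=\xi(\gamma)\,g_\gamma(\omega)^{1/2}.
\]
For $\gamma,\gamma'\in S$ and $\sigma=\gamma'\gamma^{-1}$, the corresponding entry of $V^*\tilde aV$ is
\begin{equation}\label{eq:entry}
\int_{\Omega_\sigma}a(\sigma^\omega)\,\big(g_\gamma(\omega)\,g_{\gamma'}(\sigma\omega)\big)^{1/2}\,dm_\gamma(\omega).
\end{equation}
Only paths of diameter less than $\eps$ contribute. If $\sigma\notin C$, then \eqref{eq:entry} and $a(\sigma)$ both vanish, by \eqref{eq:modulus}. If $\sigma\in C$, the integral of the square root alone is the Hellinger affinity of the probability measures $\sigma_*\Pp_\gamma$ and $\Pp_{\gamma'}$. It is at most $1$. It is at least $1-\eps$, by Theorem \ref{Thm:paths}(2) and the inequality $\sqrt{uv}\ge\min(u,v)$.

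Thus \eqref{eq:entry} differs from $a(\sigma)$ by at most $(\varpi(\eps)+\eps\|a\|_\infty)1_C(\sigma)$. The Schur test and the bound $\|V^*\tilde aV\|\le\|a\|_F$ now give \eqref{eq:goal}.
\end{proof}

Isotropy groups of positive dimension can be allowed when they are detected by a linear representation.

\begin{Cor}\label{Cor:linear}
Let $\G$ be a Hausdorff Lie groupoid acting linearly on a vector bundle over $M$, in such a way that each isotropy group acts with discrete kernel. Then $\G$ is inner exact.
\end{Cor}
\begin{proof}
Let $Q\to M$ be the frame bundle, with structure group $H=\GL_n(\Rr)$. Then $\G\ltimes Q$ is a foliation groupoid on which $H$ acts by automorphisms. The semidirect product by $H$ is the pullback of $\G$ to $Q$. It is therefore equivalent to $\G$, and its reduced algebra is $C^*_r(\G\ltimes Q)\rtimes_rH$. The same holds over $O$ and over $F$. Reduced crossed products by almost connected groups preserve exact sequences \cite{KW}, so the claim follows from Theorem \ref{Thm:exact}.
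\end{proof}

\subsection*{Testing invertibility leaf by leaf}

\begin{Prop}\label{Prop:attained}
Let $\G$ be inner exact, let $F$ be a non-empty closed saturated set, and let $a$ be a matrix over $C^*_r(\G)$. Then $\|a\|_F=\|\pi_y(a)\|$ for some $y\in F$.
\end{Prop}
\begin{proof}
We may assume $\|a\|_F>0$. Consider the closed saturated sets $F'\subset F$ with $\|a\|_{F'}=\|a\|_F$. For a chain of such sets with complements $O_i$, the union of the ideals $C^*_r(\G_{O_i})$ is dense in the ideal of $\bigcup_iO_i$. By \eqref{eq:dist}, which also holds for matrices, the intersection of the chain is again such a set. Zorn's lemma provides a minimal one, $F_0$, and it is not empty.

By minimality, $F_0$ is not the union of two proper closed saturated subsets. Therefore the saturation of any non-empty open subset of $F_0$ is open and dense in $F_0$. Baire's theorem gives a point $y$ whose orbit is dense in $F_0$. The function $z\mapsto\|\pi_z(a)\|$ is lower semicontinuous and constant on orbits, so $\|\pi_y(a)\|=\|a\|_{F_0}$.
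\end{proof}

We use the calculus of compactly supported $\G$-pseudodifferential operators \cite{LMN}, and complete the operators of order $0$ for the norm $\sup_y\|P_y\|$. Coefficient bundles are omitted from the notation of the ideals.

\begin{Thm}\label{Thm:full}
Let $\G\rightrightarrows M$ be a Hausdorff foliation groupoid, or a groupoid as in Corollary \ref{Cor:linear}, with $M$ compact. Let $F$ be closed and saturated, and let $P\in\Psi^0_\G(E_0,E_1)$ be elliptic. Then $P$ is invertible modulo $C^*_r(\G_O)$ if and only if
\[
P_y:L^2(\G_y,r^*E_0)\longrightarrow L^2(\G_y,r^*E_1)
\]
is invertible for every $y\in F$. In that case $P$ has an index in $K_0(C^*_r(\G_O))$ which maps to its analytic index in $K_0(C^*_r(\G))$.
\end{Thm}
\begin{proof}
The condition is necessary, since $\pi_y$ vanishes on $C^*_r(\G_O)$ for $y\in F$.

Conversely, put $u_c(t)=(1-t/c)_+$. Since $P$ has a parametrix, $P^*P$ is invertible modulo $C^*_r(\G)$. Hence $a=u_c(P^*P)$ lies in $C^*_r(\G)$ for some $c>0$. By assumption $\|\pi_y(a)\|<1$ for each $y\in F$, so $\|a\|_F<1$ by Proposition \ref{Prop:attained}. Thus there is $0<c'\le c$ such that $P_y^*P_y\ge c'$ for all $y\in F$.

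The element $u_{c'}(P^*P)$ of $C^*_r(\G)$ then vanishes over $F$. By exactness it belongs to $C^*_r(\G_O)$, and therefore $P^*P$ is invertible modulo this ideal. The same argument applies to $PP^*$. The last assertion is the naturality of the index.
\end{proof}

\begin{Rem}
Theorem \ref{Thm:exact} also has a consequence for the ideal structure. By \cite{BoLi}, the ideals of the reduced algebra of an inner exact principal \'etale groupoid are exactly those of the open saturated sets. So for every foliation without holonomy, amenable or not, the closed ideals of the reduced $C^*$-algebra correspond bijectively to the open saturated sets.
\end{Rem}

\section{Weak containment}\label{Sec:WC}

\subsection*{Tempered measures and means}
We return to $G\rightrightarrows Y$. An open bisection $U$ acts on functions on $G$ by $(U\cdot u)(\sigma\gamma)=u(\gamma)$ for $\sigma\in U$, the result being extended by $0$. It acts in the same way on functions on any $G$-space. Functions on $Y$ are viewed as functions on $G$ through $r$.

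A quasi-invariant Radon measure $\nu$ on $Y$ defines the Koopman representation $\kappa_\nu$ of $C_c(G)$ on $L^2(Y,\nu)$. For $a$ supported in $U$ and $\sigma\in U$, it is given by
\[
(\kappa_\nu(a)\xi)(r(\sigma))=a(\sigma)\Big(\frac{d(h_U)_*\nu}{d\nu}(r(\sigma))\Big)^{1/2}\xi(s(\sigma)).
\]

\begin{Def}
The measure $\nu$ is \emph{tempered} if $\kappa_\nu$ extends to $C^*_r(G)$. It is \emph{amenable} if it has an \emph{invariant mean}, that is, a positive unital $L^\infty(Y,\nu)$-linear map $L^\infty(G)\to L^\infty(Y,\nu)$ commuting with the action of bisections. Here $G$ carries the integral against $\nu$ of the counting measures on the fibres $G^y$.
\end{Def}

We use the following facts. An \'etale groupoid is amenable if and only if all its quasi-invariant measures are \cite[Theorem 3.3.7]{AR}. Its two $C^*$-algebras then agree and are nuclear. An amenable measure is tempered, and $\nu$ is amenable if and only if the von Neumann algebra of $(G,\nu)$ is injective \cite[Chapter 6]{AR}.

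\begin{Lem}\label{Lem:Arveson}
If $\nu$ is tempered, there is a positive unital $C_c(Y)$-linear map $\Pi_\nu:\ell^\infty(G)\to L^\infty(Y,\nu)$ such that $\Pi_\nu(U\cdot u)=U\cdot\Pi_\nu(u)$ whenever $u$ is supported over a compact subset of $s(U)$.
\end{Lem}
\begin{proof}
Represent $C^*_r(G)$ faithfully on $\ell^2(G)=\bigoplus_y\ell^2(G_y)$. By Arveson's theorem, $\kappa_\nu$ extends to a unital completely positive map $\Pi_\nu$ defined on all bounded operators on $\ell^2(G)$. Its multiplicative domain contains $C^*_r(G)$. Multiplication operators commute with $C_c(Y)$, so their images lie in the commutant $L^\infty(Y,\nu)$ of $C_c(Y)$.

Let $a\in C_c(U)$ be equal to $1$ above a neighbourhood of the given compact set. Then $U\cdot u=aua^*$, and $\Pi_\nu(aua^*)=\kappa_\nu(a)\Pi_\nu(u)\kappa_\nu(a)^*=U\cdot\Pi_\nu(u)$.
\end{proof}

The map $\Pi_\nu$ is linear over continuous functions only, whereas a mean must be linear over $L^\infty$. The random paths remove this difficulty.

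\subsection*{Reduction to flags}

\begin{Thm}\label{Thm:flags}
Assume that the Lebesgue measure on $Y$ is tempered. Then:
\begin{enumerate}
\item The groupoid $G\ltimes X$ is amenable.
\item Every tempered quasi-invariant measure on $Y$ is amenable.
\end{enumerate}
\end{Thm}
\begin{proof}
(1) For a bounded function $u$ on $G$ supported over a compact subset of $Y$, put $\Lambda(u)=\int_Y\Pi_{\mathrm{Leb}}(u)\,dy$. This functional is positive, and
\begin{equation}\label{eq:Lambda}
\Lambda(\psi\circ r)=\int_Y\psi\,dy\qquad(\psi\in C_c(Y)).
\end{equation}
For $u$ supported over a compact subset of $s(U)$, define $(U_\#u)(\sigma\gamma)=u(\gamma)/|\det D\sigma|$ for $\sigma\in U$, extended by $0$. The Jacobian is continuous, so Lemma \ref{Lem:Arveson} and a change of variables give
\begin{equation}\label{eq:Lambdainv}
\Lambda(U_\#u)=\Lambda(u).
\end{equation}

Let $\mu$ be a quasi-invariant measure on $X$. We construct an invariant mean for $\mu$. We write the arrows of $G\ltimes X$ with range $x$ as pairs $(x,\gamma)$ with $\gamma\in G^{p(x)}$.

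\medskip\emph{Transport.} Fix $C$ and $\eps$, and apply Theorem \ref{Thm:paths}. Let $\Theta$ be the map of Lemma \ref{Lem:transport} in the appendix. For $x\in p^{-1}(K)$ and $\gamma\in G$ with $|r(\gamma)-p(x)|\le\eta$, let $m_{x,\gamma}$ be the law of $\Theta(\omega,\gamma)$ when $\omega$ has law $\Pp_{x,\{r(\gamma)\}}$. It is a probability measure on $G^{p(x)}$, Borel in $x$.

Let $\sigma\in C$ have source $p(x)$, and let $\sigma'$ be the arrow with source $r(\gamma)$ in the bisection defining $h_\sigma$. Almost surely $\sigma^\omega=\sigma'$. The equivariance of $\Theta$ and Theorem \ref{Thm:paths}(2) give
\begin{equation}\label{eq:transport}
\|\sigma\,m_{x,\gamma}-m_{\sigma x,\sigma'\gamma}\|\le\eps
\end{equation}
whenever both measures are defined.

\medskip\emph{Approximate means.} For $\varphi\in L^1(X,\mu)$ and a bounded Borel function $u$ on $G\ltimes X$, define a function on $G$ by
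\[
I(\varphi,u)(\gamma)=\int_{p^{-1}(K)}\varphi(x)\,k_x(r(\gamma))\,\big\langle m_{x,\gamma},u(x,\cdot)\big\rangle\,d\mu(x).
\]
The integrand is understood to be $0$ where $k_x(r(\gamma))=0$. This function depends only on the class of $u$ in $L^\infty(G\ltimes X)$. Its modulus is at most $\|u\|_\infty\,\psi\circ r$, where $\psi=\int_{p^{-1}(K)}|\varphi(x)|k_x\,d\mu(x)$. The function $\psi$ is \emph{continuous}, with compact support and integral at most $\|\varphi\|_1$. By positivity and \eqref{eq:Lambda}, the formula
\[
\int_X\E(u)\,\varphi\,d\mu=\Lambda\big(I(\varphi,u)\big)
\]
defines a positive contraction $\E:L^\infty(G\ltimes X)\to L^\infty(X,\mu)$. It is $L^\infty(X,\mu)$-linear, because $I(\varphi,u)$ depends only on the product $\varphi u$. By \eqref{eq:Lambda} again, $\E(1)$ is the characteristic function of $p^{-1}(K)$.

\medskip\emph{Invariance.} Let $U$ be an open bisection and let $\varphi$ be supported over a compact set $K_0\subset s(U)$. Assume that $C$ contains $U\cap s^{-1}(K_0)$ and that $\eps<\dist(K_0,\Rr^q\setminus s(U))$. For $x$ over $K_0$, let $\sigma_x\in U$ be the arrow with source $p(x)$, and put $x'=\sigma_xx$. By uniqueness of lifts, $U$ agrees with the bisection defining $h_{\sigma_x}$ over the ball of radius $\eps$ about $p(x)$.

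Let $\varphi'\mu$ be the image of $\varphi\mu$ under $x\mapsto x'$, and let $u'=U\cdot u$. For $\gamma'\in G$ we have
\begin{align*}
I(\varphi',u')(\gamma')&=\int\varphi(x)\,k_{x'}(r(\gamma'))\,\big\langle m_{x',\gamma'},u'(x',\cdot)\big\rangle\,d\mu(x),\\
\big(U_\#I(\varphi,u)\big)(\gamma')&=\int\varphi(x)\,\big((h_U)_\#k_x\big)(r(\gamma'))\,\big\langle\sigma_xm_{x,\gamma},u'(x',\cdot)\big\rangle\,d\mu(x).
\end{align*}
In the second line $\gamma'=\sigma'\gamma$ with $\sigma'\in U$, and both sides vanish if $r(\gamma')\notin r(U)$. Where both densities are positive, \eqref{eq:transport} applies. So the difference of the two lines is bounded in modulus by $\|u\|_\infty\,\psi'(r(\gamma'))$, where
\[
\psi'=\int|\varphi(x)|\,\Big(\big|k_{x'}-(h_U)_\#k_x\big|+\eps\,k_{x'}\Big)\,d\mu(x).
\]
This function is continuous with compact support, and its integral is at most $2\eps\|\varphi\|_1$ by Theorem \ref{Thm:paths}(3). Using \eqref{eq:Lambda} and \eqref{eq:Lambdainv}, we obtain
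\begin{equation}\label{eq:almost}
\Big|\int\E(U\cdot u)\,\varphi'\,d\mu-\int\E(u)\,\varphi\,d\mu\Big|\le2\eps\,\|\varphi\|_1\|u\|_\infty .
\end{equation}

Now let $C$ run through a compact exhaustion of $G$, let $\eps\to0$, and take a cluster point of the maps $\E$ for pointwise weak-$*$ convergence. It is positive, unital and $L^\infty(X,\mu)$-linear. By \eqref{eq:almost} it commutes with the bisections coming from $G$. These cover $G\ltimes X$, so by $L^\infty$-linearity it commutes with all bisections. Hence every quasi-invariant measure on $X$ is amenable, which proves (1).

\medskip
(2) Let $\nu$ be tempered, and let $x_0:Y\to X$ be a constant section. For $\varphi\in C_c(X)$ put $\tilde\varphi(\gamma)=\varphi(\gamma\,x_0(s(\gamma)))$. The map $\varphi\mapsto\Pi_\nu(\tilde\varphi)$ is positive, $C_c(Y)$-linear and equivariant, and it sends $\psi\circ p$ to $\psi$. It is therefore given by a measurable family of probability measures $\beta_y$ on the fibres $p^{-1}(y)$, such that $\sigma_*\beta_{s(\sigma)}=\beta_{r(\sigma)}$ for almost all $\sigma$.

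The measure $\mu=\int\beta_y\,d\nu(y)$ is then quasi-invariant, and it has an invariant mean by (1). Pull a function on $G$ back to $G\ltimes X$, apply this mean, and integrate against the $\beta_y$. The result is an invariant mean for $\nu$.
\end{proof}

\begin{Thm}\label{Thm:WC}
A Hausdorff foliation groupoid $\G$ is amenable if and only if the canonical map $C^*(\G)\to C^*_r(\G)$ is an isomorphism.
\end{Thm}
\begin{proof}
We may replace $\G$ by $G$. If the two algebras agree, then every quasi-invariant measure is tempered, including the Lebesgue measure. By Theorem \ref{Thm:flags}(2) they are all amenable, so $G$ is amenable. The converse was recalled above.
\end{proof}

\begin{Cor}\label{Cor:BC}
Assume that the Lebesgue measure is tempered, or equivalently that its von Neumann algebra is injective.
\begin{enumerate}
\item The algebra $C^*_r(G)$ is exact, and the Baum--Connes assembly map of $G$ is split injective.
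\item If $G$ preserves a conformal structure, in particular if $q=1$, then $G$ is amenable and its assembly map is bijective.
\end{enumerate}
\end{Cor}
\begin{proof}
The two hypotheses are equivalent by Theorem \ref{Thm:flags}(2).

(1) Since $p$ is proper and surjective, $C^*_r(G)$ embeds in the nuclear algebra $C^*_r(G\ltimes X)$. Moreover $G$ acts amenably on a space whose anchor map is proper and has a continuous section. This is strong amenability at infinity, which implies split injectivity of the assembly map for second countable Hausdorff \'etale groupoids \cite{BP}.

(2) Let $\beta_y$ be the probability measure on $p^{-1}(y)$ which is invariant under the orthogonal group of the conformal structure. This family is $G$-invariant. The last paragraph of the proof of Theorem \ref{Thm:flags} therefore applies to every quasi-invariant measure $\nu$, and $G$ is amenable. Amenable groupoids satisfy the Baum--Connes conjecture by Tu's theorem \cite{Tu}.
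\end{proof}

\subsection*{Manifolds with foliated boundary}
Let $M$ be a compact manifold whose boundary carries a foliation $\F$, with normal bundle $N$ and Hausdorff holonomy groupoid $\Hol$. Write a collar of the interior as $\partial M\times[1,\infty)_t$, where $1/t$ is a boundary defining function. In a foliation chart, with $y$ transverse and $z$ longitudinal, the Lie structure of Rochon \cite{Ro} is spanned by $\partial_t$, $t^{-1}\partial_y$ and $\partial_z$. Its groupoid $\G_\F$ is the pair groupoid over the interior and $(N\oplus\Rr)\rtimes\Hol$ over $\partial M$; see also \cite{DS}. It need not be Hausdorff. Near a holonomy map $h$, a chart of $\G_\F$ is obtained by writing a pair of interior points as
\begin{equation}\label{eq:chart}
\big((y,z,t),\ (h^{-1}(y)-v/t,\ z',\ t-\tau)\big)
\end{equation}
and using $(y,z,z',v,\tau,1/t)$ as coordinates up to $1/t=0$.

We say that the \emph{Fredholm criterion} holds if, for every $b\in C_c^\infty(\G_\F)$, the operator $1+b$ is Fredholm on $L^2$ of the interior whenever the operators $1+\pi_m(b)$, $m\in\partial M$, have uniformly bounded inverses. This is the case when $\Hol$ is amenable, which is the situation considered in \cite{BL}. The next result is a converse. It may be compared with Roe's results on property A for warped cones \cite{Roe}.

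\begin{Thm}\label{Thm:boundary}
If the Fredholm criterion holds, then the von Neumann algebra of $(\partial M,\F)$ is injective. If $\F$ has codimension one or is transversely conformal, the Fredholm criterion holds if and only if $\Hol$ is amenable.
\end{Thm}
\begin{proof}
Applying the criterion to the operators $1-b^*b/\lambda$ with $\lambda>\|b\|_{\partial M}^2$, we see that the essential norm of any $b\in C_c^\infty(\G_\F)$ is at most $\|b\|_{\partial M}$.

Using half-densities, identify $L^2$ of the collar with $L^2(\partial M)\otimes L^2(dt)$. Let $\kappa$ be the representation of $C_c^\infty(\Hol)$ on $L^2(\partial M)$. Choose functions $\theta_i$ supported in foliation charts with $\sum\theta_i^2=1$, and a probability density $\psi\in C_c^\infty(\Rr^q\times\Rr)$. For large $t$, define
\[
Q=\sum_i\theta_iQ_i\theta_i,\qquad(Q_i\xi)(y,z,t)=\int\psi(v,\tau)\,\xi(y-v/t,z,t-\tau)\,dv\,d\tau .
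\]
Let $a\in C_c^\infty(\Hol)$, and let $\chi(t)$ be a cutoff function supported far out in the collar and equal to $1$ near infinity. In the charts \eqref{eq:chart}, the operator $b=\chi\,\kappa(a)Q$ has a smooth compactly supported kernel. Thus $b\in C_c^\infty(\G_\F)$.

For $m\in\partial M$, the source fibre of $\G_\F$ at $m$ is $\Hol_m\times(N_m\oplus\Rr)$. On it, $\pi_m(b)$ is the product of $\pi_m(a)\otimes1$ and a family of convolutions by probability measures in the second factor. Hence $\|b\|_{\partial M}\le\|a\|_{C^*_r(\Hol)}$.

Now let $\xi\in C^\infty(\partial M)$ and $\zeta\in C_c^\infty(1,2)$ be unit vectors, and put $\zeta_n(t)=n^{-1/2}\zeta(t/n)$. The unit vectors $\xi\otimes\zeta_n$ tend weakly to $0$, and $\|(Q-1)(\xi\otimes\zeta_n)\|\to0$. So the essential norm of $b$ is at least $\|\kappa(a)\xi\|$. We conclude that
\[
\|\kappa(a)\|\le\|a\|_{C^*_r(\Hol)} .
\]
Under the Morita equivalence with a transversal, $\kappa$ corresponds to $\kappa_{\mathrm{Leb}}$. The Lebesgue measure is therefore tempered, and Corollary \ref{Cor:BC} applies.
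\end{proof}

\begin{Ex}
Let a surface group act on $\mathrm{SU}(2)$ by left translations, through a non-abelian free subgroup, and let $\F$ be the suspension foliation. It is Riemannian and without holonomy. It is not amenable, since a non-amenable group acts freely on a transversal and preserves a probability measure. The Fredholm criterion therefore fails on the product of this foliated manifold with $[0,1]$, and \eqref{eq:seq} is not exact for the corresponding Lie manifold. Some restriction on the isotropy groups, such as the one in Corollary \ref{Cor:linear}, is thus needed in Theorem \ref{Thm:exact}.
\end{Ex}

\appendix

\section{Transport of arrows along paths}

An arrow with range $\omega(1)$ need not admit a continuation along the whole of $\omega$. The following substitute for parallel transport was used in Theorem \ref{Thm:flags}.

\begin{Lem}\label{Lem:transport}
There is a Borel map $\Theta$, defined on the pairs $(\omega,\gamma)\in\Omega\times G$ with $r(\gamma)=\omega(1)$, such that $\Theta(\omega,\gamma)\in G^{\omega(0)}$ and
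\[
\Theta(\sigma\omega,\sigma^\omega\gamma)=\sigma\,\Theta(\omega,\gamma)\qquad\text{whenever }\omega\in\Omega_\sigma .
\]
\end{Lem}
\begin{proof}
Let $U_1,U_2,\dots$ be open bisections covering $G$. Given $(\omega,\gamma)$, consider the arrows $\tau^\omega\gamma$, where $\tau$ runs through the arrows such that $\omega\in\Omega_\tau$. They form a non-empty subset of $G_{s(\gamma)}$, and they are pairwise distinct by Lemma \ref{Lem:cont}(3). Let $n$ be the least integer such that one of them lies in $U_n$. The corresponding $\tau$ is unique, since $s$ is injective on $U_n$. We set $\Theta(\omega,\gamma)=\tau^{-1}$.

By Lemma \ref{Lem:cont}(2), the pair $(\sigma\omega,\sigma^\omega\gamma)$ produces the same subset of $G_{s(\gamma)}$, with $\tau$ replaced by $\tau\sigma^{-1}$. This gives the equivariance.

Finally, for all $i$ and $n$, the existence of $\tau\in U_i$ with $\omega\in\Omega_\tau$ and $\tau^\omega\gamma\in U_n$ is an open condition on $(\omega,\gamma)$, and this $\tau$ is a continuous function of $\omega(0)$. Hence $\Theta$ is Borel.
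\end{proof}

\end{document}
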